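\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\def\a{{\mathfrak{a}}} \def\c{{\mathfrak{c}}} \def\m{{\mathfrak{m}}}
\def\Z{{\mathbb{Z}}} \def\Q{{\mathbb{Q}}} \def\R{{\mathbb{R}}} \def\P{{\mathbb{P}}}
\def\sO{{\mathcal{O}}} \def\sL{{\mathcal{L}}} \def\sF{{\mathcal{F}}}
\def\sG{{\mathcal{G}}} \def\sH{{\mathcal{H}}}
\def\fS{{\mathfrak{S}}} \def\fY{{\mathfrak{Y}}}
\def\Hom{{\mathrm{Hom}}} \def\Ext{{\mathrm{Ext}}} \def\Ann{{\mathrm{Ann}}}
\def\Spec{{\mathrm{Spec\;}}} \def\Div{{\mathrm{div}}} \def\adj{{\mathrm{adj}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{claim}{Claim}
\newtheorem*{clproof}{Proof of Claim}
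\numberwithin{equation}{section}

\title[Finitistic test ideals of normal pairs]{Finitistic test ideals of normal pairs\\ and a counterexample in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Divisorial tight closure has two test ideals, one defined by ideals and the other by the injective hull. We prove that they agree when $K_X+\Delta$ is numerically $\R$-Cartier. This answers a question of Takagi and covers all normal surface pairs. On the other hand, for every prime $p$ we construct a three-dimensional complete normal local domain of characteristic $p$ whose test ideal strictly contains its big test ideal. Thus, for normal rings, the conjecture of Lyubeznik and Smith holds up to dimension two and fails in dimension three.
\end{abstract}

\maketitle

\section*{Introduction}

A reduced F-finite ring $R$ of characteristic $p>0$ has two test ideals. The original one, due to Hochster and Huneke \cite{HH1}, is $\tau(R)=\bigcap_I(I:I^*)$, where $I^*$ is the tight closure of an ideal $I$. The big test ideal $\widetilde{\tau}(R)\subseteq\tau(R)$ is the annihilator of the tight closure of zero in the injective hulls of the residue fields. The first governs tight closure of ideals. The second is the one that can be described by Frobenius splittings and compared with multiplier ideals. Lyubeznik and Smith \cite{LS2} conjectured that the two are equal. Equality is known for $\Q$-Gorenstein rings \cite{AM}, for graded rings \cite{LS1} and for isolated singularities \cite{LS2}. In dimension at most three, Williams \cite{Wi} proved that $\tau(R)=R$ implies $\widetilde{\tau}(R)=R$. Further results on this implication are due to MacCrimmon \cite{Ma} and Aberbach-Polstra \cite{AP}.

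The same problem arises for pairs. Given a boundary $\Delta$ on a normal scheme $X=\Spec R$, an ideal $\a$ and a real number $\lambda>0$, Takagi \cite{Ta} introduced divisorial tight closure and its big test ideal $\widetilde{\tau}^{\mathrm{div}}((R,\Delta);\a^\lambda)$. He proved that this ideal agrees with the adjoint ideal after reduction modulo $p\gg0$. He also defined the analogue $\tau^{\mathrm{div}}((R,\Delta);\a^\lambda)$ of $\tau(R)$, and asked whether the two ideals coincide when $K_X+\Delta$ is $\R$-Cartier. He noted that they do if $K_X+\Delta$ is $\Q$-Cartier of index prime to $p$ (\cite[Remark 3.3 (ii)]{Ta}).

We answer this question under a weaker hypothesis, and show that some hypothesis is needed as soon as the dimension is three.

\begin{mainthm}[\textup{Theorems \ref{equal} and \ref{differ}}]\ 
\begin{enumerate}
\item Let $R$ be an F-finite normal domain and $\Delta$ be a boundary on $X=\Spec R$ such that $K_X+\Delta$ is numerically $\R$-Cartier. Let $\a$ be a nonzero ideal vanishing on no component of $\lfloor\Delta\rfloor$, and let $\lambda>0$. Then
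$$\tau^{\mathrm{div}}((R,\Delta);\a^\lambda)=\widetilde{\tau}^{\mathrm{div}}((R,\Delta);\a^\lambda).$$
This applies if $K_X+\Delta$ is $\R$-Cartier, and to every pair with $\dim R\leq2$.
\item Over every algebraically closed field of positive characteristic there is a three-dimensional complete normal local domain $R$ such that
$$\widetilde{\tau}(R)\subsetneq\tau(R).$$
\end{enumerate}
\end{mainthm}

The proof of (1) follows the approach of Williams, MacCrimmon and Aberbach-MacCrimmon through a well-chosen system of parameters. The additional ingredient is Fujita's vanishing theorem, which takes the place of the periodicity of the symbolic powers of the canonical module. Numerical hypotheses of this kind were used to compare multiplier ideals with big test ideals in \cite{dFDTT}.

The ring in (2) is a double cover (a triple cover if $p=2$) of the hypersurface
$$l_0l_1l_2l_3l_4+tz^6=0,$$
where the $l_i$ are general linear forms in $x,y,z$. This hypersurface is a family of surface singularities over the $t$-line, and their resolution graphs contain loops. We construct a Weil divisor whose monodromy around these loops is given by powers of $t$. Its multiples have sections modulo high powers of $t$ that violate an inequality satisfied by all true sections. The big test ideal sees only true sections, whereas $\tau(R)$ also sees the approximate ones. Building sheaves on an infinite cyclic cover of a formal scheme is an idea taken from Tate's curve and Mumford's construction \cite{Mu}.

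We know of no earlier counterexample that is normal and of dimension three. Our ring is complete, and we do not obtain one of finite type over a field. It is not weakly F-regular. Hence it says nothing about whether weak F-regularity implies strong F-regularity, or about whether F-regular type implies klt type.

\section{Divisorial tight closure and its two test ideals}

In this section, we fix notation and recall the definitions from \cite[\S3]{Ta}.

Let $R$ be an F-finite normal domain of characteristic $p>0$ and $X=\Spec R$. The ring $R$ is excellent and has a dualizing complex \cite{Ga}. The letter $q$ always denotes a power $p^e$. For an $\R$-divisor $D$, we write $R(D)=H^0(X,\sO_X(\lfloor D\rfloor))$. Let $\Delta$ be a boundary, that is, an $\R$-divisor with coefficients in $[0,1]$. We denote by $R^{\circ,\Delta}$ the set of nonzero elements of $R$ vanishing on no component of $\lfloor\Delta\rfloor$. Fix an ideal $\a$ meeting $R^{\circ,\Delta}$ and a real number $\lambda>0$.

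Let ${}^e\!R((q-1)\Delta)$ be $R((q-1)\Delta)$ with $R$ acting as usual on the left and through $q$-th powers on the right. For an element $z$ of an $R$-module $M$, put $z^q=1\otimes z\in{}^e\!R((q-1)\Delta)\otimes_RM$.

\begin{defn}[\textup{\cite[Definition 3.1, Remark 3.3]{Ta}}]
The \textit{divisorial $(\Delta,\a^\lambda)$-tight closure} of zero in $M$, abbreviated here to $0^*_M$, is the set of $z\in M$ for which some $c\in R^{\circ,\Delta}$ satisfies $c\a^{\lceil\lambda q\rceil}z^q=0$ for all large $q$. For an ideal $I$, define $I^*$ by $I^*/I=0^*_{R/I}$. Let $E=\bigoplus_\m E_R(R/\m)$, where $\m$ runs through the maximal ideals. We put
$$\widetilde{\tau}^{\mathrm{div}}((R,\Delta);\a^\lambda)=\Ann_R(0^*_E),\qquad
\tau^{\mathrm{div}}((R,\Delta);\a^\lambda)=\bigcap_{I\subseteq R}(I:I^*).$$
For $\Delta=0$ and $\a=R$, these are the ideals $\widetilde{\tau}(R)$ and $\tau(R)$.
\end{defn}

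Any $R$-linear map $M\to N$ sends $0^*_M$ into $0^*_N$. Let $0^{*\mathrm{fg}}_E\subseteq0^*_E$ be the union of the $0^*_M$ over all submodules $M\subseteq E$ of finite length. The next lemma is standard when $\Delta=0$ (cf. \cite[\S8]{HH1}).

\begin{lem}\label{fg}
Every submodule of finite length of $E_R(R/\m)$ is contained in a submodule isomorphic to $R/I$ for some $\m$-primary ideal $I$. Moreover,
$$\tau^{\mathrm{div}}((R,\Delta);\a^\lambda)=\Ann_R(0^{*\mathrm{fg}}_E).$$
\end{lem}

\begin{proof}
Since $R_\m$ is excellent and reduced, every power of $\m$ contains an irreducible $\m$-primary ideal $I$ by \cite{Ho}. For such an ideal $(0:I)_E\cong R/I$. This gives the first assertion and the inclusion $\subseteq$.

Conversely, let $I$ be any ideal and $x\in I^*$. Each module $R/(I+\m^n)$ embeds in a finite direct sum of copies of $E$, and the components of the image of $x$ lie in $0^{*\mathrm{fg}}_E$. Hence $\Ann_R(0^{*\mathrm{fg}}_E)\,x\subseteq\bigcap_{\m,n}(I+\m^n)=I$.
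\end{proof}

\section{Numerically $\R$-Cartier log canonical divisors}

In this section, we prove the first half of Main Theorem. We keep the notation of the previous section.

\begin{defn}[\textup{cf. \cite{dFDTT}}]
An $\R$-divisor $D$ on $X$ is \textit{numerically $\R$-Cartier} if there are a projective birational morphism $f:Y\to X$ with $Y$ normal and an $f$-numerically trivial $\R$-Cartier divisor $N$ on $Y$ such that $f_*N=D$.
\end{defn}

Every $\R$-Cartier divisor has this property. If $\dim R\leq2$, then every $\R$-divisor has it: take a resolution and Mumford's numerical pull-back.

We call a nonzero ideal of $R$ \textit{large} if it is contained in no prime ideal of height one. Products of large ideals are large, and every large ideal meets $R^{\circ,\Delta}$. For an integral divisor $D$, the ideal $R(D)R(-D)$ is large.

\begin{prop}\label{uniform}
Assume that $K_X+\Delta$ is numerically $\R$-Cartier, and put $L_q=R(qK_X+(q-1)\Delta)$. Then there is $c_0\in R^{\circ,\Delta}$ such that $c_0H^i_\m(L_q)=0$ for all $q$, all maximal ideals $\m$ and all $i<\dim R_\m$.
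\end{prop}

\begin{proof}
Take $f:Y\to X$ and $N$ with $f_*N=K_X+\Delta$ as in the definition.

\begin{claim}
There is a large ideal which annihilates $H^i_\m(R(f_*P))$ for all $f$-numerically trivial Cartier divisors $P$, all $\m$ and all $i<\dim R_\m$.
\end{claim}

\begin{clproof}
Let $\omega_R^\bullet$ be a dualizing complex whose lowest nonzero cohomology is in degree zero. Let $\sH^j$ $(j\geq0)$ be the cohomology sheaves of $\omega_Y^\bullet=f^!\omega_R^\bullet$. For $j>0$, the annihilator of $\sH^j$ in $R$ is large, because $X$ is regular and $f$ is an isomorphism in codimension one on $X$.

We use Fujita's vanishing theorem over a Noetherian base \cite[Theorem 1.5]{Ke}. It gives an ample divisor $H$ on $Y$ such that $H^i(Y,\sF(H+P))=0$ for all $i>0$, all $f$-nef Cartier divisors $P$, and each of the finitely many sheaves $\sF=\sO_Y,\sH^j$. The ideal
$$\c=H^0(Y,\sO_Y(H))\cdot H^0(Y,\sO_Y(-H))\subseteq R$$
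is large. Multiplication on $\sF(P)$ by a product of two such sections factors through $\sF(H+P)$. Therefore $\c H^i(Y,\sF(P))=0$ for $i>0$.

Now let $P$ be $f$-numerically trivial and put $V=\mathbf{R}\Gamma(Y,\sO_Y(P))$. By Grothendieck duality,
$$\mathbf{R}\Hom_R(V,\omega_R^\bullet)\cong\mathbf{R}\Gamma(Y,\omega_Y^\bullet(-P)).$$
For $n>0$, the module $\Ext^n_R(V,\omega_R^\bullet)$ is thus filtered by subquotients of the $H^i(Y,\sH^j(-P))$ with $i+j=n$. So it is annihilated by a large ideal independent of $P$.

By the negativity lemma (see \cite[\S2]{BMP} for excellent schemes), an $f$-numerically trivial Cartier divisor with effective push-forward is effective. Hence $H^0(V)=R(f_*P)$. The modules $H^i(V)$ with $i>0$ are annihilated by $\c$, and they vanish for $i>\dim R$. Consider the exact sequence
$$\Ext^n_R(V,\omega_R^\bullet)\to\Ext^n_R(R(f_*P),\omega_R^\bullet)\to\Ext^{n+1}_R(\tau_{>0}V,\omega_R^\bullet).$$
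For $n>0$, its middle term is annihilated by a large ideal independent of $P$. Local duality finishes the proof of the claim.
\end{clproof}

Write $N=\sum r_jN_j$, where the $N_j$ are Cartier and the $r_j$ are linearly independent over $\Q$. Each $N_j$ is then $f$-numerically trivial, and so is $P_q=\sum\lfloor qr_j\rfloor N_j$. The integral divisors
$$D_q=qK_X+\lfloor(q-1)\Delta\rfloor-f_*P_q$$
have bounded coefficients and are supported on a fixed divisor, so they form a finite set. If $a\in R(-D_q)$ and $b\in R(D_q)$, then multiplication by $ab$ on $L_q$ factors through $R(f_*P_q)$. We may therefore take $c_0$ in the product of the ideal of the claim with the finitely many ideals $R(D_q)R(-D_q)$.
\end{proof}

\begin{lem}\label{koszul}
Let $L$ be a finite module over a $d$-dimensional local ring $(R,\m)$, and suppose that $c_0H^i_\m(L)=0$ for $i<d$. Then for every system of parameters $\mathbf{x}$, the element $c_0^d$ annihilates the kernel of the natural map $L/(\mathbf{x})L\to H^d_\m(L)$.
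\end{lem}

\begin{proof}
Let $K^\bullet$ be the cohomological Koszul complex of $\mathbf{x}$. Then $L/(\mathbf{x})L=H^d(K^\bullet\otimes\mathbf{R}\Gamma_\m L)$. Truncation gives an exact sequence
$$H^d(K^\bullet\otimes\tau_{<d}\mathbf{R}\Gamma_\m L)\to L/(\mathbf{x})L\to H^0(K^\bullet\otimes H^d_\m(L))\subseteq H^d_\m(L),$$
and its first term is annihilated by $c_0^d$.
\end{proof}

\begin{thm}\label{equal}
If $K_X+\Delta$ is numerically $\R$-Cartier, then $0^*_E=0^{*\mathrm{fg}}_E$. In particular,
$$\tau^{\mathrm{div}}((R,\Delta);\a^\lambda)=\widetilde{\tau}^{\mathrm{div}}((R,\Delta);\a^\lambda).$$
\end{thm}

\begin{proof}
Let $z\in0^*_E$. We may assume that $z\in E_R(R/\m)$ for one maximal ideal $\m$. Take $c\in R^{\circ,\Delta}$ with $c\a^{\lceil\lambda q\rceil}z^q=0$ for all large $q$, and take $c_0$ as in Proposition \ref{uniform}. From now on all modules are localized at $\m$, and $d=\dim R_\m$. If $d\leq1$, then ${}^e\!R((q-1)\Delta)$ is flat on the right and there is nothing to prove. So let $d\geq2$.

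Put $\omega=R(K_X)$. Since $R$ is normal, $E_R(R/\m)\cong H^d_\m(\omega)$. Choose a system of parameters $x_1,\dots,x_d$ with $x_1,x_2\in R(K_X)R(-K_X)$. After replacing the $x_i$ by powers, we may write $z=[u/(x_1\cdots x_d)]$ with $u\in\omega$.

Let $T_q={}^e\!R((q-1)\Delta)\otimes_R\omega$, and define $\mu:T_q\to L_q$ by $\mu(r\otimes u')=ru'^q$. For $i=1,2$, write $x_i=\sum_ja_{ij}b_{ij}$ with $a_{ij}\in R(K_X)$ and $b_{ij}\in R(-K_X)$, and define
$$\nu_i:L_q\to T_q,\qquad\nu_i(l)=\sum_jb_{ij}^ql\otimes a_{ij}.$$
Both $\nu_i\mu$ and $\mu\nu_i$ are multiplication by $x_i^q$. It follows that $x_2^q\nu_1=\nu_2\mu\nu_1=x_1^q\nu_2$.

Let $q$ be large, let $a\in\a^{\lceil\lambda q\rceil}$, and put $y=c_0^dca\otimes u\in T_q$. Since $caz^q=0$, the class of $cau^q$ in $L_q/(x_1^q,\dots,x_d^q)L_q$ maps to zero in $H^d_\m(L_q)$. By Lemma \ref{koszul}, $\mu(y)=\sum_ix_i^ql_i$ for some $l_i\in L_q$. Applying $x_2^q\nu_1$, we obtain
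$$x_1^qx_2^qy=x_1^{2q}\nu_2(l_1)+x_2^q\sum_{i\geq2}x_i^q\nu_1(l_i).$$
Hence $(x_1\cdots x_d)^qy\in(x_1^{2q},\dots,x_d^{2q})T_q$.

Let $z'$ be the class of $x_1\cdots x_du$ in $M=\omega/(x_1^2,\dots,x_d^2)\omega$. We have shown that $c_0^dc\,\a^{\lceil\lambda q\rceil}z'^q=0$ for all large $q$, so $z'\in0^*_M$. The module $M$ has finite length and the natural map $M\to E$ sends $z'$ to $z$. Thus $z\in0^{*\mathrm{fg}}_E$. The last assertion follows from Lemma \ref{fg}.
\end{proof}

Together with \cite[Proposition 3.4 (3) and Theorem 5.3]{Ta}, this gives descriptions of divisorial F-regularity and of adjoint ideals in terms of ideals alone.

\begin{cor}
Assume that $K_X+\Delta$ is numerically $\R$-Cartier. Then $(R,\Delta)$ is divisorially F-regular if and only if every ideal of $R$ equals its divisorial $\Delta$-tight closure. If $((R,\Delta);\a^\lambda)$ is reduced from characteristic zero to characteristic $p\gg0$ as in \cite[Theorem 5.3]{Ta}, then $\adj((X,\Delta);\a^\lambda)=\bigcap_I(I:I^*)$.
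\end{cor}

\section{A Weil divisor with monodromy $t$}

In this section, we construct the divisor on which the counterexample rests. The Frobenius map is not used here.

Let $\Bbbk$ be an algebraically closed field. Choose linear forms $l_i\in\Bbbk[x,y,z]$, indexed by $i\in\Z/5\Z$, defining five distinct lines $C_i\subset\P^2$. We require that no three are concurrent and that $z$ vanishes at none of the ten nodes of $C=\sum C_i$. Put
$$A=\Bbbk[[x,y,z,t]]/(l_0l_1l_2l_3l_4+tz^6),\qquad X=\Spec A,\qquad X^\circ=X\setminus\{\m\},$$
where $\m$ is the maximal ideal. The singular locus of $X$ is the curve $V(x,y,z)$, so $A$ is a normal domain. Let $K$ be its quotient field.

Let $X'\to X$ be the blow-up of $\m$. Its exceptional divisor is the union of the five planes $\{l_i=0\}\subset\P^3$. Let $\Pi$ be the plane $\{l_0=0\}$, let $v=\mathrm{ord}_\Pi$, and let $K_v$ be the completion of $K$ at $v$. Note that $v(t)=1$. We say that a nonzero element $g\in K_v$ is \textit{non-degenerate} at a point $Q\in\Pi$ if the residue of $g/t^{v(g)}$ in $\Bbbk(\Pi)$ is a unit at $Q$.

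Let $Y\to X$ be the blow-up of $(x,y,z)$. If $w$ denotes the fiber coordinate on the total space of $\sO_{\P^2}(-1)$, then $Y$ is given by
$$l_0l_1l_2l_3l_4+twz^6=0.$$
Its exceptional divisor is $Z=\{w=0\}$, and its closed fiber is $\{t=w=0\}=C$. The local ring $O$ of $Y$ at the generic point of $C_0$ is regular with parameters $t$ and $w$. There we use the chart in which $w$ is the function $z\in A$. Since $\Bbbk(\Pi)=\Bbbk(C_0)(w/t)$, the valuation $v$ is the order function of $O$. The prime ideal $tO$ corresponds to the divisor $H_0=V(t,l_0)\subset X$.

\begin{prop}\label{divisor}
There are a Weil divisor $L$ on $X$ and a dense open subset $\Pi^\circ\subset\Pi$, on which $tzl_1l_2l_3l_4\neq0$, with the following properties. The divisor $L$ is zero on $\Spec O[1/w]$, and:
\begin{enumerate}
\item $v(g)\geq n$ for all $n\geq0$ and all $g\in A(-nL)$.
\item Let $Q\in\Pi^\circ$ be a closed point, and let $a\geq2$ and $b$ be integers. For every sufficiently large $n$, there are a section
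$$\sigma\in H^0\bigl(X^\circ,\sO_X(-nL)/t^{an}\sO_X(-nL)\bigr)$$
and an element $\sigma_0\in O$ representing $\sigma$ at the generic point of $H_0$, such that $v(\sigma_0)=n-b$ and $\sigma_0$ is non-degenerate at $Q$.
\end{enumerate}
\end{prop}

We first construct $L$. Let $S$ be the surface $l_0l_1l_2l_3l_4+uz^6=0$ in the total space of $\sO_{\P^2}(-1)$, now with fiber coordinate $u$. It is smooth along $\{u=0\}=C$, and $\sO_S(-C)|_C=\sO_C(1)$. Hence $C\cdot C_i=-1$ and $C_i^2=-5$. Let $\fS$ and $\fY$ be the formal completions of $S$ and $Y$ along $C$. Write $j_+=\max(j,0)$. The substitution $u=tw$ gives
$$\sO_\fY=\prod_{j\in\Z}\sO_\fS(-j_+C)\,t^{-j}.$$
If a function $F$ on $\fS$ has order $d$ along $C_0$, then $Ft^{-j}=(F/u^d)w^dt^{d-j}$, and so
\begin{equation}\label{value}
v(Ft^{-j})=2d-j.
\end{equation}

Let $\widetilde{C}\to C$ be the following infinite cyclic covering. Its components are copies $C_i^k$ of $C_i$, for $k\in\Z$, and $C_i^k$ is joined to $C_{i+1}^{k+1}$ and to $C_{i+2}^{k+1}$ over the corresponding nodes of $C$. We call $k$ the \textit{level} of $C_i^k$ and put $C^k=\sum_iC_i^k$. The covering is connected, because the loop formed by $C_0,C_1,C_2$ changes the level by one. It extends to \'etale coverings $\widetilde{\fS}\to\fS$ and $\widetilde{\fY}\to\fY$. On $\widetilde{\fS}$, each $C_i^k$ has self-intersection $-5$ and meets two lines of level $k+1$ and two of level $k-1$.

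For $n\geq0$, define an $\sO_{\widetilde{\fY}}$-module by
$$\widetilde{\sL}_n=\prod_{j\in\Z}\sO_{\widetilde{\fS}}\Bigl(-\sum_k(j+kn)_+C^k\Bigr)\,t^{-j}.$$
Near a smooth point of $\widetilde{C}$ of level $k$, it is generated by $t^{kn}$. Near a node, write $u=u_1u_2$, where $u_1$ defines $C^k$ and $u_2$ defines $C^{k+1}$. There $\fY$ is given by $u_1u_2=tw$, and $\widetilde{\sL}_n=t^{kn}(t,u_2)^n$. Let $\gamma$ be the deck transformation raising levels by one. The sections $\sigma$ of $\widetilde{\sL}_n$ satisfying $\gamma^*\sigma=t^n\sigma$ form a coherent sheaf on $\fY$, whose pull-back is $\widetilde{\sL}_n$.

By Grothendieck's existence theorem \cite[\S5.1]{EGA}, this sheaf is the completion of a coherent sheaf $\sL_n$ on $Y$. By the same theorem, completion does not change the global sections of a coherent sheaf. The ideal $(t,u_2)$ of $\Bbbk[[u_1,u_2,t,w]]/(u_1u_2-tw)$ is invertible outside the origin. Therefore, outside the ten nodes of $C$, the sheaf $\sL_1$ is invertible and $\sL_1^{\otimes n}\cong\sL_n$.

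Choose a generator $s$ of $\sL_1$ at the generic point of $C_0$. Since $Y\setminus Z=X\setminus V(x,y,z)$, we can define $L$ by
$$\sL_1|_{Y\setminus Z}=\sO_X(-L)\,s.$$
Then $L$ is zero on $\Spec O[1/w]$, and
$$A(-nL)s^n=\bigcup_rH^0(Y,\sL_n(rZ)).$$
Over the completion of $O$, restriction to level zero gives a second trivialization of $\sL_1$, in which $s$ becomes a unit. Let $\Pi^\circ$ be the set of points of $\Pi$ where this unit is non-degenerate and $tzl_1l_2l_3l_4\neq0$. We may then compute $v$, and test non-degeneracy on $\Pi^\circ$, in the level zero trivialization.

\begin{proof}[Proof of Proposition \ref{divisor}]
(1) A section of $\sL_n(rZ)$ pulls back to a series $\sum_jF_jt^{-j}$, where $F_j$ is a section of $\sO_{\widetilde{\fS}}(r\widetilde{C})$ of order at least $j+kn$ along $C^k$. Fix $j$ with $F_j\neq0$, and put $d_k=\min_i\mathrm{ord}_{C_i^k}F_j$. These numbers are finite since $\widetilde{\fS}$ is connected, and $d_k\geq-r$. The divisor of $F_j$ has degree zero on a line $C_i^k$ attaining the minimum, so
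$$5d_k\geq2d_{k-1}+2d_{k+1}.$$
In terms of $\delta_k=d_{k+1}-2d_k$, this reads $\delta_{k-1}\geq2\delta_k$.

Suppose that $\delta_0>0$. Then $\delta_k\to\infty$ as $k\to-\infty$. On the other hand, $d_k<d_{k+1}/2$ for all $k\leq0$, so $-r\leq d_k\leq\max(d_1,0)$ for these $k$. This is a contradiction. Hence $2d_0\geq d_1\geq j+n$, and (\ref{value}) gives $v(F_jt^{-j})\geq n$ at level zero. Since $j$ was arbitrary, (1) follows.

(2) We construct a section supported on finitely many levels. The convex function $\phi(k)=\frac34 2^k-k-\frac12$ vanishes at $k=1$ and is at least $\frac14$ at all other integers. Fix $r\geq1$ with $\phi(\pm(r+1))>a$, and fix a multiple $\nu$ of $2^{r+1}$ with $\frac32\nu-4\geq\max(b,0)$. Given $n$, let $\mu$ be a multiple of $2^{r+1}$ nearest to $\frac34n$, and define integers
$$d_k=2^k\mu-2^{-k}\nu+4\quad(|k|\leq r+1),\qquad j=d_1-n.$$
They satisfy
\begin{equation}\label{degree}
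5d_k-2d_{k-1}-2d_{k+1}=4\quad(|k|\leq r),\qquad 2d_0-j=n-\tfrac32\nu+4.
\end{equation}
As $n\to\infty$, we have $d_k=\frac342^kn+O(1)$ and $d_k-j-kn=\phi(k)n+O(1)$, while $d_1-j-n=0$. Also $\frac342^k+\phi(k)\geq\frac54$ for all integers $k\neq0$. So for all large $n$,
\begin{align}
d_k&\geq(j+kn)_+&&\text{for }|k|\leq r+1,\label{inside}\\
d_k&\geq(j+kn+an)_+&&\text{for }k=\pm(r+1),\label{ends}\\
2d_k-j-kn&>n&&\text{for }0<|k|\leq r.\label{others}
\end{align}

Let $\Gamma=\sum_{|k|\leq r}C^k$, a projective nodal curve, and consider the invertible sheaf
$$\sG=\sO_{\widetilde{\fS}}\Bigl(-\sum_{|k|\leq r+1}d_kC^k\Bigr)\Big|_{an\Gamma}$$
on its thickening $an\Gamma$. Let $P\in C_0^0$ be the point over the image of $Q$ under $(x:y:z:t)\mapsto(x:y:z)$. It is a smooth point of $\Gamma$.

\begin{claim}
The sheaf $\sG$ has a global section $F$ which generates it at $P$.
\end{claim}

\begin{clproof}
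The sheaf $\sG$ has a filtration with quotients $\sG(-i\Gamma)|_\Gamma$, where $0\leq i<an$. Each component of $\Gamma$ has intersection number at least $1$ with $-\Gamma$. By (\ref{degree}), these quotients thus have degree at least $4$ on every component, whereas $\omega_\Gamma$ has degree at most $2$. By Serre duality, $H^1$ vanishes for each quotient, and also for $\sG|_\Gamma(-P)$. So $\sG|_\Gamma$ has a section not vanishing at $P$, and this section lifts to $\sG$.
\end{clproof}

By (\ref{inside}) and (\ref{ends}), there is a natural map
$$\sG\to\sO_{\widetilde{\fS}}\Bigl(-\sum_k(j+kn)_+C^k\Bigr)\Big/\sO_{\widetilde{\fS}}\Bigl(-\sum_k(j+kn+an)_+C^k\Bigr).$$
Its target is the coefficient of $t^{-j}$ in $\widetilde{\sL}_n/t^{an}\widetilde{\sL}_n$. Thus $Ft^{-j}$ is a global section of $\widetilde{\sL}_n/t^{an}\widetilde{\sL}_n$ supported on $\Gamma$. The locally finite sum
$$\sum_{k\in\Z}t^{-kn}(\gamma^k)^*(Ft^{-j})$$
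is multiplied by $t^n$ under $\gamma^*$, so it descends to a global section of $\sL_n/t^{an}\sL_n$ on $Y$. Let $\sigma$ be its restriction to $V(t)\cap X^\circ\subset Y\setminus Z$, and let $\sigma_0s^n$ be a lift of it at the generic point of $C_0$.

In the level zero trivialization, $\sigma_0s^n$ is congruent modulo $t^{an}$ to
$$\sum_{|k|\leq r}F^{(k)}t^{-j-kn},$$
where $F^{(k)}$ is the germ of $F$ along $C_0^k$. By (\ref{value}) and (\ref{others}), the terms with $k\neq0$ have value greater than $n$. The term with $k=0$ has value $n-\frac32\nu+4\leq\min(n-b,n)$, and it is non-degenerate at $Q$ by the claim. It remains to multiply $\sigma$ and $\sigma_0$ by a suitable power of $t$.
\end{proof}

\begin{rem}
The bound in (1) is a rational multiple of $n$ because the roots of $2T^2-5T+2$ are rational. This is the reason for using five lines. For a cycle of curves, as in a cusp singularity, the corresponding roots are irrational. Rationality matters below, where the two test ideals are separated by an element at which an inequality becomes an equality.
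\end{rem}

\section{A normal threefold whose two test ideals differ}

In this section, we prove the second half of Main Theorem. We keep the notation of the previous section and assume that $\Bbbk$ has characteristic $p>0$. Put $m=2$ if $p$ is odd and $m=3$ if $p=2$. We pass to a cyclic cover of degree $m$ whose canonical class is the pull-back of $(m-1)L$. The branch divisor is provided by the next lemma.

\begin{lem}\label{branch}
There are a closed point $Q\in\Pi^\circ$, linear forms $g_1,g_2$ in $x,y,z,t$, and a nonzero element $h\in A(mL)$ with the following properties.
\begin{enumerate}
\item $t$, $\xi=g_1/t$ and $\eta=g_2/t$ form a regular system of parameters of $X'$ at $Q$.
\item $G=\Div(h)+mL$ is a nonzero reduced divisor, and its strict transform on $X'$ is regular at $Q$.
\item $h=\theta^m$ for some $\theta\in K_v$ such that $v(\theta)>0$ and $\theta/(\xi\eta)$ is non-degenerate at $Q$.
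\end{enumerate}
\end{lem}

\begin{proof}
Take a nonzero $h_*\in A(L)$ with $v(h_*)\geq0$. Choose $Q\in\Pi^\circ$ outside the strict transforms of the supports of $L$ and $\Div(h_*)$. Then $X'$ is regular at $Q$, and $t$ defines $\Pi$ there. Choose $g_1,g_2$ as in (1), and put
$$h_0=h_*^m\bigl((g_1g_2)^m+t^{2m+1}\bigr)\in A(mL).$$

Let $N$ be large. Choose $h_1\in\m^NA(mL)$ such that $\Div(h_1)+mL$ and $\Div(h_0)+mL$ have no common component. Since $t\notin K^p$, we may assume that $\rho=h_0/h_1\notin K^p$, replacing $h_1$ by $(1+t)h_1$ if necessary. Then $d\rho\neq0$, so $d\rho$ vanishes along only finitely many prime divisors.

For $\epsilon\in\Bbbk$, put $G_\epsilon=\Div(h_0+\epsilon h_1)+mL$. No two of these divisors have a common component. Along a multiple component of $G_\epsilon$, the function $\rho+\epsilon$ vanishes to order at least two, and so $d\rho$ vanishes. Hence $G_\epsilon$ is reduced for all but finitely many $\epsilon$. Take $h=h_0+\epsilon h_1$ for such an $\epsilon$.

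By the choice of $Q$, we have $A(mL)\subset t^{-r}\sO_{X',Q}$ for some $r$. So if $N$ is large enough, then
$$h=(h_*t^2)^m\bigl((\xi\eta)^m+t\cdot(\text{a unit of }\sO_{X',Q})\bigr).$$
As $h_*$ is a power of $t$ times a unit at $Q$, this proves (2). Hensel's lemma gives (3), because $p$ does not divide $m$.
\end{proof}

Let $R$ be the integral closure of $A$ in $K(\theta)\subset K_v$. It is a three-dimensional complete normal local domain with residue field $\Bbbk$, and $v$ is centered at its maximal ideal. In codimension one, $\Spec R\to X$ is a tame cyclic cover of degree $m$ branched exactly along $G$. If $G'$ is the reduced preimage of $G$, then a computation at each prime divisor of $X$ gives
\begin{equation}\label{decomposition}
R(-nG')=\bigoplus_{i=n}^{n+m-1}\theta^iA(-iL).
\end{equation}
Put $\beta=v(\theta)+1$ and $B=(m-1)\beta$. By Proposition \ref{divisor} (1),
\begin{equation}\label{bound}
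v(g)\geq n\beta\qquad\text{for all }n\geq0\text{ and }g\in R(-nG').
\end{equation}

Next we describe the $p^{-e}$-linear maps on $R$. We write $F^e_*R$ for $R$ regarded as a module over itself through $q$-th powers. Let $\Omega$ be a generator of the free $A$-module $(\bigwedge^3\Omega_{A/\Bbbk})^{**}$. Its divisor on $\Spec R$ is $(m-1)G'$. Let $\mathcal{C}$ be the Cartier operator on rational $3$-forms, and put $\Phi_e(g)=\mathcal{C}^e(g\Omega)/\Omega$. By duality for the Frobenius map (cf. \cite[\S1.3]{BK}), the $R$-linear maps $F^e_*R\to R$ are exactly the maps
\begin{equation}\label{maps}
f\mapsto\Phi_e(gf),\qquad g\in R(-(q-1)(m-1)G'),
\end{equation}
and the same description holds locally on $\Spec R$.

The elements $t,\xi,\eta$ form a $p$-basis of $K$, of $K(\theta)$ and of $K_v=\Bbbk(\xi,\eta)((t))$. For $g=\sum_{0\leq i,j,k<q}g_{ijk}^qt^i\xi^j\eta^k$, put $T_e(g)=g_{000}$. Write
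$$\Omega=\omega_0\,\frac{dt}{t}\wedge\frac{d\xi}{\xi}\wedge\frac{d\eta}{\eta},\qquad\alpha=v(\omega_0).$$
Near $Q$, the divisor of $\Omega$ is supported on $\Pi$, so $\omega_0/(\xi\eta)$ is non-degenerate at $Q$. We have $\Phi_e(g)=T_e(g\omega_0)/\omega_0$. The definition of $T_e$ gives the following two facts.
\begin{itemize}
\item[(a)] $v(T_e(g))\geq v(g)/q$.
\item[(b)] If $v(g)=0$ and $g$ is non-degenerate at $Q$, then $v(T_e(g))=0$.
\end{itemize}
For (b), note that the value at $Q$ of the residue of $T_e(g)$ is the $q$-th root of that of $g$.

The two test ideals will be separated by the ideal of finite colength
$$J=\{f\in R\mid v(f)+\alpha>B\}.$$

\begin{prop}\label{big}
$\widetilde{\tau}(R)\subseteq J$.
\end{prop}

\begin{proof}
Fix a nonzero $f\in J$. If $g$ is as in (\ref{maps}), then $v(g)\geq(q-1)B$ by (\ref{bound}). By (a),
$$v(\Phi_e(gf))+\alpha\geq\frac{v(g)+v(f)+\alpha}{q}>B.$$
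So $\varphi(f)\in J$ for every $e$ and every $\varphi\in\Hom_R(F^e_*R,R)$. Now use the isomorphism
$$F^e_*R\otimes_RE\cong\Hom_R(\Hom_R(F^e_*R,R),E).$$
It shows that $f\otimes\zeta=0$ for all $\zeta\in(0:J)_E$. Hence $(0:J)_E\subseteq0^*_E$, and we take annihilators.
\end{proof}

Maps into $R/t^\kappa R$ do not obey the same bound.

\begin{prop}\label{approximate}
There is a nonzero test element $c\in R$ with the following property. For every sufficiently large $\kappa$, there are an integer $e$ and an $R$-linear map
$$\psi:F^e_*R\to R/t^\kappa R$$
such that $\psi(c)$ is the class of an element of $R\setminus J$.
\end{prop}

\begin{proof}
We first choose $c$. Let $\Sigma\subset X$ be the union of the singular loci of $X$ and $G$. The scheme $\Spec R$ is regular over $X\setminus\Sigma$. By Lemma \ref{branch}, the strict transform of $\Sigma$ on $X'$ does not contain $Q$. So some $c_1\in A$ vanishes on $\Sigma$ and has an initial form which does not vanish at $Q$. In particular, $c_1$ is non-degenerate at $Q$.

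Since $R[1/c_1]$ is regular, some power $c_1^N$ is a test element by \cite[Theorem 3.4]{HH2}. This means that $c_1^Nf^q\in I^{[q]}$ for all ideals $I$, all $f\in I^*$ and all $q$. Put $c=c_1^N(g_1g_2)^{m-2}$. It is again a test element, and $c/(\xi\eta)^{m-2}$ is non-degenerate at $Q$.

Now we construct $\psi$. Since $R$ is normal of dimension three, $H^2_\m(R)$ has finite length. Let $t^{\kappa_0}$ annihilate it. Given $\kappa\geq1$, apply Proposition \ref{divisor} (2) with
$$a=2(\kappa+\kappa_0),\qquad b=v(c)+\alpha-B,\qquad n=(m-1)(q-1),$$
where $q$ is sufficiently large. We obtain $\sigma$ and $\sigma_0$.

Lift $\sigma$ to sections $\sigma_U$ of $\sO_X(-nL)$ over the members $U$ of an open cover of $X^\circ$. By (\ref{decomposition}) and (\ref{maps}), the map $f\mapsto\Phi_e(\theta^n\sigma_Uf)$ preserves regular functions on the preimage of $U$. As $an\geq(\kappa+\kappa_0)q$, these maps agree modulo $t^{\kappa+\kappa_0}$ on overlaps. They thus define an $R$-linear map
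$$F^e_*R\to H^0(V,\sO_V/t^{\kappa+\kappa_0}\sO_V),$$
where $V$ is the punctured spectrum of $R$. For each $i$, there is an exact sequence
$$0\to R/t^iR\to H^0(V,\sO_V/t^i\sO_V)\to H^2_\m(R).$$
Reduction from $i=\kappa+\kappa_0$ to $i=\kappa$ induces multiplication by $t^{\kappa_0}$ on the last term, which is zero. Hence the reduction of our map modulo $t^\kappa$ takes values in $R/t^\kappa R$. Call it $\psi$, and let $f\in R$ represent $\psi(c)$. We compare $f$ with
$$f_0=\Phi_e(\theta^n\sigma_0c)\in K(\theta).$$

\begin{claim}
We have $v(f_0)=B-\alpha$. Moreover, $v(f-f_0)\geq\kappa-r$ for an integer $r$ independent of $\kappa$ and $q$.
\end{claim}

\begin{clproof}
The value of $\theta^n\sigma_0c\omega_0$ is
$$n(\beta-1)+(n-b)+v(c)+\alpha=n\beta+B=qB.$$
This element becomes non-degenerate at $Q$ after division by $(\xi\eta)^{n+(m-2)+1}=(\xi\eta)^{(m-1)q}$. So
$$\theta^n\sigma_0c\omega_0=\bigl(t^B(\xi\eta)^{m-1}\bigr)^qg,$$
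where $v(g)=0$ and $g$ is non-degenerate at $Q$. By (b), $v(f_0\omega_0)=B$. This is the first assertion.

Let $O'$ be the integral closure of $O$ in $K(\theta)$. We examine $(f-f_0)/t^\kappa$ at the height one primes of $O'$. Those not containing $w$ correspond to prime divisors of $\Spec R$. Since $L$ is zero on $\Spec O[1/w]$, the element $\sigma_0$ is a section of $\sO_X(-nL)$ there. Hence $f_0$ is regular at all these primes. At the primes containing $t$, which lie over $H_0$, we also have $f\equiv f_0$ modulo $t^\kappa$, because $\sigma_0$ represents $\sigma$.

It remains to consider the finitely many primes containing $w$. Choose $r_1$ such that the function $w^{r_1}\theta^{m-1}$ and the form $w^{r_1}\Omega$ are regular at them. Then the form
$$w^{r_1q}\theta^n\sigma_0c\,\Omega=(w^{r_1}\theta^{m-1})^{q-1}\sigma_0c\cdot w^{r_1}\Omega$$
is regular at these primes. The Cartier operator preserves regular forms, so $w^{r_1}f_0\Omega$ is regular there too. Thus $w^rf_0$ is regular at these primes for some $r\geq0$ depending only on $r_1$ and $\Omega$. We conclude that $w^r(f-f_0)\in t^\kappa O'$. Since $v$ is nonnegative on $O'$ and $v(t)=v(w)=1$, the second assertion follows.
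\end{clproof}

If $\kappa>r+B-\alpha$, then the claim gives $v(f)+\alpha=B$, so $f\notin J$.
\end{proof}

\begin{thm}\label{differ}
The three-dimensional complete normal local domain $R$ satisfies $\widetilde{\tau}(R)\subseteq J$ and $\tau(R)\not\subseteq J$. In particular, $\widetilde{\tau}(R)\subsetneq\tau(R)$ and $0^{*\mathrm{fg}}_E\subsetneq0^*_E$.
\end{thm}

\begin{proof}
By Proposition \ref{big}, we only have to rule out that $\tau(R)\subseteq J$. Suppose that it holds. By Lemma \ref{fg} and Matlis duality,
$$(0:J)_E\subseteq(0:\tau(R))_E=0^{*\mathrm{fg}}_E.$$
The left-hand side has finite length, so it is contained in $0^*_M$ for a single submodule $M\subset E$ of finite length. By Lemma \ref{fg}, we may assume that $M\cong R/I$.

Let $c$ be as in Proposition \ref{approximate}. Since $c$ is a test element, $c\otimes\zeta=0$ in $F^e_*R\otimes_RM$ for all $e$ and all $\zeta\in(0:J)_E$. Take $\kappa$ so large that $t^\kappa M=0$ and the proposition applies. We obtain $\psi$ and an element $f\notin J$ representing $\psi(c)$. The map
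$$\psi\otimes\mathrm{id}:F^e_*R\otimes_RM\to(R/t^\kappa R)\otimes_RM=M$$
sends $c\otimes\zeta$ to $f\zeta$. Therefore $f\in\Ann_R((0:J)_E)=J$, a contradiction.
\end{proof}

\begin{rem}
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{enumerate}
\item At every non-maximal prime of $R$, the canonical divisor is numerically $\R$-Cartier, since the localization has dimension at most two. So it is not enough to impose the hypothesis of Theorem \ref{equal} on the punctured spectrum.
\item Let $\Delta$ be an effective $\Q$-divisor on $\Spec R$ with $K_R+\Delta$ $\Q$-Cartier, where $K_R=\Div(\Omega)=(m-1)G'$. Write $n(K_R+\Delta)=\Div(g)$. Then $g\in R(-n(m-1)G')$, so by (\ref{bound}) the log discrepancy of $v$ is $\alpha-v(g)/n\leq\alpha-B$. Hence the multiplier ideal of $(R,\Delta)$, defined by all divisorial valuations, is contained in $J$ for every such $\Delta$. Thus $\tau(R)$ is not contained in the sum of all these multiplier ideals. For big test ideals, the containment in multiplier and adjoint ideals is the easy half of the comparison theorems (cf. \cite[Theorem 5.1]{Ta}).
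\end{enumerate}
\end{rem}

\end{document}
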